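\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\cost}{{\rm cost}}
\newcommand{\OPT}{{\rm OPT}}
\newcommand{\EM}{{\rm EM}}
\newcommand{\MET}{{\rm MET}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\diam}{{\rm diam}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Near-Tight Bounds for Metric Retraction and their Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Decompositions whose loss depends on the local growth of balls give tight bounds for the metric Ramsey problem and for probabilistic embedding into ultrametrics. They also give the best known bound, $O(\log k/\log\log k)$, for retracting a metric space onto a subspace of $k$ points, which is the 0-extension problem. In this paper we show that this bound is optimal up to a factor of $O(\log\log\log k)$.

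We prove that both the metric relaxation and the stronger earthmover relaxation of 0-extension have integrality gap $\Omega(\log k/(\log\log k\cdot\log\log\log k))$. The previous lower bounds were $\Omega(\log^{2/3}k)$ and $\Omega(\sqrt{\log k})$, respectively. The proof uses a new family of metric spaces, which we call \emph{twisted towers}.

Up to the same triple logarithm, this determines the approximability of 0-extension under the Unique Games Conjecture, and the best quality of flow sparsifiers obtained by contractions.
\end{abstract}

\section{Introduction}

Many results in metric embedding are proved by cutting a metric space into balls and charging each cut to the ratio between the sizes of two balls. These ratios telescope over the scales. The idea has a probabilistic form \cite{CKR,FHRT,FRT,MN} and a deterministic form, Bartal's metric Ramsey decomposition \cite{B21}. It gives asymptotically tight bounds for probabilistic embedding into ultrametrics \cite{B96,FRT}, for the metric Ramsey problem \cite{BLMN,MN,B21}, and for multi-embedding \cite{B21}.

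One of its earliest uses was to \emph{retraction}. Here a subspace $T$ of $k$ terminals is given, and all other points must be mapped into $T$ while stretching distances as little as possible on average. In this case the method has not been known to be close to optimal. It pays the full diameter of a cluster whenever two points are separated, and one might hope to do much better by moving gradually from one terminal to another.

We show that in general almost nothing can be gained. Throughout the paper,
\[
\Lambda(k)=\frac{\log k}{\log\log k\cdot\log\log\log k}.
\]

\begin{itemize}
\item {\bf Twisted Towers:} Our main tool is a metric space built from copies of a high-girth expander at geometrically decreasing scales. Each two consecutive copies act on a common binary register. We prove a rigidity lemma for maps of this space into itself: a map that stays near the identity at one scale, and far from it at the next, has large stretch. A retraction must leave the identity at some scale, and so it has no cheap choice. Apart from the existence of Ramanujan graphs, the analysis is elementary.

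\item {\bf Retraction and 0-Extension:} The 0-extension problem and its metric relaxation were introduced by Karzanov \cite{Kar}. Calinescu, Karloff and Rabani \cite{CKR} showed that the integrality gap is $O(\log k)$ and $\Omega(\sqrt{\log k})$. Fakcharoenphol, Harrelson, Rao and Talwar \cite{FHRT} improved the upper bound to $O(\log k/\log\log k)$. To our knowledge, the best lower bound so far is $\Omega(\log^{2/3}k)$, due to Schwartz and Tur \cite{ST}. For the earthmover relaxation of \cite{CKNZ} it is $\Omega(\sqrt{\log k})$, due to Karloff, Khot, Mehta and Rabani \cite{KKMR}.

We prove a lower bound of $\Omega(\Lambda(k))$ for both relaxations.

\item {\bf Decomposability and Aspect Ratio:} Terminal metrics with decomposability parameter $\tau$ admit rounding with loss $O(\tau)$ \cite{AFHKTT,LN}. Since always $\tau=O(\log k)$, our bound rules out a loss of $O(\tau^{1-\e})$ for any fixed $\e>0$. For terminal metrics of aspect ratio $\Phi$ we obtain a gap of $\Omega(\sqrt\Phi/\log\log\Phi)$, which nearly meets the $O(\sqrt\Phi)$ approximation of \cite{KKMR}.

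\item {\bf Hardness of Approximation:} Earthmover gaps translate into hardness results under the Unique Games Conjecture \cite{MNRS}. Under this conjecture, the algorithm of \cite{FHRT} is therefore within a factor $O(\log\log\log k)$ of the best possible.

\item {\bf Vertex Sparsifiers:} Every network with $k$ terminals has a flow sparsifier of quality $O(\log k/\log\log k)$ that is a convex combination of contractions \cite{Moi,LM}. We show that such sparsifiers require quality $\Omega(\Lambda(k))$.
\end{itemize}

The factor $\log\log\log k$ between the upper and lower bounds remains open.

\subsection{Further Related Work}

The closest construction to ours is that of Schwartz and Tur \cite{ST}. They form a randomized twisted product of two graphs, and show that a cheap 0-extension would give an approximate splitting of it. The idea of using twisting as the obstruction is theirs. Our construction has an unbounded number of levels, and the rigidity lemma is what carries the obstruction from each level to the next.

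Uniform measures on the orbits of a group of isometries were used to obtain earthmover lower bounds in \cite{KN,KKMR}. Random signings of expanders are studied in \cite{BL}, and the argument we use for their spectral gap is a simple relative of that in \cite{Tre}. Labeling a high-girth graph at random, so that distant paths read differently, is an idea from graphical small cancellation \cite{Gro}. Abelian covers were used to map high-girth graphs into Hamming cubes in \cite{AGS}. The truncated exponential thresholds in Section~\ref{sec:main} adapt a standard device from random partitions, as in \cite{B96}.

Retraction is closely related to the extension of Lipschitz maps into Banach spaces \cite{LN,MM}. There one may average over terminals, which is exactly what our fractional solution does. Our result gives no new bound for that problem.

\subsection{Preliminaries}

The \emph{aspect ratio} of a finite metric space $(T,d)$ is the ratio between its largest and smallest nonzero distances. For probability measures $\nu,\nu'$ on $T$, the \emph{earthmover distance} $W(\nu,\nu')$ is the minimum of $\E\, d(y,y')$ over all couplings of $y\sim\nu$ and $y'\sim\nu'$.

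\begin{definition}
Let $T\subseteq X$. A \emph{retraction} of $X$ onto $T$ is a map $f:X\to T$ that fixes every point of $T$.
\end{definition}

\subsection{Retraction Theorems}

\begin{definition}[0-Extension]
An instance consists of a finite set $X$, a set $T\subseteq X$ of terminals, a metric $d$ on $T$, and a weight $c(u,v)\ge0$ for each unordered pair in $X$. The cost of a retraction $f$ is
\[
\cost(f)=\sum_{\{u,v\}}c(u,v)\,d(f(u),f(v)),
\]
and $\OPT$ is the least cost of a retraction.
\end{definition}

\begin{definition}[Relaxations]
The value $\MET$ of the \emph{metric relaxation} is the minimum of $\sum c(u,v)\rho(u,v)$ over all pseudometrics $\rho$ on $X$ that extend $d$. The value $\EM$ of the \emph{earthmover relaxation} is the minimum of $\sum c(u,v)W(\nu_u,\nu_v)$ over all families $(\nu_u)_{u\in X}$ of probability measures on $T$ in which $\nu_t$ is the point mass at $t$ for each $t\in T$.
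\end{definition}

We have $\MET\le\EM\le\OPT$. By \cite{FHRT}, also $\OPT\le O(\log k/\log\log k)\cdot\MET$, where $k=|T|$.

\begin{theorem}[Retraction Lower Bound]\label{thm:main}
For every sufficiently large $k$ there is an instance of 0-extension with $k$ terminals such that
\[
\MET\le\EM\le2\qquad\text{and}\qquad\OPT=\Omega(\Lambda(k)).
\]
In particular, there are a finite metric space $(X,\rho)$ and a subspace $T$ of $k$ points such that, for every random retraction $f:X\to T$, some distinct $u,v\in X$ satisfy $\E\,\rho(f(u),f(v))\ge\Omega(\Lambda(k))\cdot\rho(u,v)$.
\end{theorem}

\begin{theorem}[Bounded Aspect Ratio]\label{thm:aspect}
For every sufficiently large $\Phi$ there is an instance whose terminal metric has aspect ratio at most $\Phi$, with $\EM\le2$ and $\OPT=\Omega(\sqrt\Phi/\log\log\Phi)$.
\end{theorem}

\subsection{Hardness of Approximation}

\begin{theorem}\label{thm:hard}
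Assume the Unique Games Conjecture. There is an absolute constant $c_0>0$ such that, for every sufficiently large fixed $k$, it is NP-hard to approximate 0-extension with $k$ terminals within a factor $c_0\Lambda(k)$.
\end{theorem}

\subsection{Vertex Sparsifiers}

\begin{definition}
Let $G$ be an undirected network with vertex set $X$, capacities $c$ and terminals $T$. For a retraction $f$, let $G_f$ be the network on $T$ obtained by contracting each set $f^{-1}(t)$ to $t$ and adding parallel capacities. A \emph{contraction-based flow sparsifier} is a convex combination $H$ of networks $G_f$. It has \emph{quality} $q$ if every set of demands between terminals that can be routed in $H$ can be routed in $G$ with congestion at most $q$.
\end{definition}

Such sparsifiers of quality $O(\log k/\log\log k)$ exist \cite{LM} and can be found efficiently \cite{CLLM,EGKRTT,MM}.

\begin{theorem}\label{thm:sparse}
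For every sufficiently large $k$ there is a network with $k$ terminals for which every contraction-based flow sparsifier has quality $\Omega(\Lambda(k))$.
\end{theorem}

\section{Notation}

The construction has one parameter, a sufficiently large integer $m$. All constants, including those in asymptotic notation, are absolute. Random choices are uniform and independent unless stated otherwise. We write $[h]=\{1,\dots,h\}$, and $|z|$ for the Hamming weight of a binary vector $z$.

For a walk $P$ in a graph, $|P|$ is its length. If $\sigma$ labels the edges by binary vectors, $\sigma(P)$ is the sum modulo $2$ of the labels along $P$, with multiplicity. Deleting an immediate backtrack does not change $\sigma(P)$. We use two facts about girth. A non-backtracking walk shorter than the girth is a path. A closed walk shorter than the girth uses every edge an even number of times, and so its labels sum to zero.

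\subsection{Labeled Expanders}

\begin{lemma}\label{lem:base}
There is a constant $C_0$ such that for every sufficiently large $m$ the following exist:
\begin{itemize}
\item an $18$-regular graph $B=(V,E)$ of girth greater than $50m$, with $|V|\le2^{C_0m}$, and a proper coloring of its edges by the colors $0,\dots,17$;
\item an integer $M$ with $2m\le M\le C_0m$, and labelings $\sigma,\tau:E\to\F_2^M$, where each $\sigma(e)$ is a standard basis vector.
\end{itemize}
They satisfy:
\begin{enumerate}
\item[(a)] If $P,P'$ are vertex-disjoint paths, one of which may have length zero, and $m/2\le|P|+|P'|\le m$, then $|\sigma(P)+\sigma(P')|>m/4$.
\item[(b)] Let $\alpha,\beta\in\F_2^M$ and $\phi:V\to\R$. If $\beta\ne0$, or if $\alpha=\beta=0$ and $\E\phi=0$, then
\[
\E\phi^2\le10\,\E_{e=\{a,b\}\in E}\Big(\phi(a)-(-1)^{\alpha\cdot\sigma(e)+\beta\cdot\tau(e)}\phi(b)\Big)^2 .
\]
\end{enumerate}
\end{lemma}

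\begin{proof}
Let $r\equiv1\pmod4$ be a large prime modulo which $17$ is not a square. Lubotzky, Phillips and Sarnak \cite{LPS} construct a connected bipartite $18$-regular graph on $r(r^2-1)$ vertices, with girth at least $4\log_{17}r-1$ and second largest eigenvalue at most $2\sqrt{17}$. The conditions on $r$ are congruence conditions modulo $68$. So for large $m$ we may take $17^{13m}\le r\le2\cdot17^{13m}$. The resulting graph $B$ has girth greater than $50m$, and $2^m\le|V|\le2^{C_1m}$ for an integer constant $C_1$. Being regular and bipartite, it has a proper edge coloring with $18$ colors. Since $2\sqrt{17}/18<1/2$, every $\psi:V\to\R$ satisfies
\begin{equation}\label{eq:gap}
\Var\,\psi\le\E_{\{a,b\}\in E}(\psi(a)-\psi(b))^2 .
\end{equation}

Set $M=2^{32C_1+16}m$ and let each $\sigma(e)$ be a random basis vector. Fix $P,P'$ as in (a), and reveal their labels one at a time. Each label repeats an earlier one with conditional probability at most $m/M$. If there are $t$ repeats then $|\sigma(P)+\sigma(P')|\ge m/2-2t$. A violation of (a) thus requires $t\ge m/8$, and has probability at most $2^m(m/M)^{m/8}$. Paths of length at most $m$ are determined by their endpoints. Hence (a) fails with probability at most $|V|^4\,2^m(m/M)^{m/8}\le2^{-m}$. Fix $\sigma$ satisfying (a).

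Next let each $\tau(e)$ be a random vector. For fixed $\alpha$ and $\beta\ne0$, the signs
\[
s(e)=(-1)^{\alpha\cdot\sigma(e)+\beta\cdot\tau(e)}
\]
are uniform and independent. Say that $\chi:V\to\{\pm1\}$ violates $e=\{a,b\}$ if $\chi(a)\ne s(e)\chi(b)$. By Hoeffding's inequality, a fixed $\chi$ violates fewer than a quarter of the edges with probability at most $\exp(-|E|/8)=\exp(-9|V|/8)$. For large $m$ we have $4^M2^{|V|}\exp(-9|V|/8)<1$. So we may fix $\tau$ such that, for all $\alpha$ and all $\beta\ne0$, every $\chi$ violates at least a quarter of the edges.

The second case of (b) follows from \eqref{eq:gap}. For the first, write $\mathcal E(\phi)=\E_e(\phi(a)-s(e)\phi(b))^2$. Then $\sqrt{\mathcal E}$ is a seminorm, and $\mathcal E(\phi)\le4\E\phi^2$. Write $\phi=\chi\psi$ with $\psi=|\phi|$ and $\chi$ taking values $\pm1$, and let $\bar\psi=\E\psi$. By \eqref{eq:gap},
\[
\E(\phi-\bar\psi\chi)^2=\Var\,\psi\le\mathcal E(\phi).
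\]
By the choice of $\tau$ we have $\mathcal E(\chi)\ge1$, and so
\[
\bar\psi\le\sqrt{\mathcal E(\bar\psi\chi)}\le\sqrt{\mathcal E(\phi)}+\sqrt{\mathcal E(\phi-\bar\psi\chi)}\le3\sqrt{\mathcal E(\phi)} .
\]
Thus $\E\phi^2=\bar\psi^2+\Var\,\psi\le10\,\mathcal E(\phi)$.
\end{proof}

We fix these objects, and write $d_B$ for the shortest path metric of $B$.

\section{Twisted Towers}

\subsection{The Construction}

Let $h=\lceil\log_2m\rceil+1$ and $w_j=2^{h-j}$ for $j\in[h]$. Thus $w_h=1$ and $m\le w_1<2m$. The points of the tower are
\[
T=\prod_{j=1}^h\big(V\times\F_2^M\times\Z_{18w_j}\big).
\]
At level $j$, a point $x$ has a \emph{position} $b_j(x)\in V$, a \emph{register} $z_j(x)\in\F_2^M$ and a \emph{dial} $\theta_j(x)\in\Z_{18w_j}$. Note that
\begin{equation}\label{eq:size}
\log|T|=\Theta(m\log m).
\end{equation}
We write $\mu$ for the uniform probability measure on $T$.

For $j\in[h]$ and a color $\kappa$, define an involution $g_{j,\kappa}$ of $T$. Let $e$ be the edge of color $\kappa$ at $b_j(x)$. Then $g_{j,\kappa}$ does the following:
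\begin{itemize}
\item it moves $b_j$ to the other end of $e$;
\item it adds $\tau(e)$ to $z_j$;
\item if $j>1$, it adds $\sigma(e)$ to $z_{j-1}$.
\end{itemize}
We call $\{x,g_{j,\kappa}x\}$ a \emph{$j$-edge over $e$}. The $j$-edges form a simple $18$-regular graph on $T$. We write $g_j$ for $g_{j,\kappa}$ with a random color $\kappa$.

So the register $z_j$ is scrambled by level $j$, and changed one bit at a time by level $j+1$. The dials serve to make level $j$ move at speed about $1/w_j$, while all levels move simultaneously. There are four \emph{moves} at level $j$:
\begin{itemize}
\item do nothing;
\item add $1$ to $\theta_j$;
\item subtract $1$ from $\theta_j$;
\item \emph{cross}: apply $g_{j,\kappa}$ if $\theta_j=\kappa w_j$ for some color $\kappa$, and otherwise do nothing.
\end{itemize}
Each move is a permutation of $T$ whose inverse is a move at the same level. Moves at different levels commute, since each reads only its own position and dial, and acts on the registers by translation. A \emph{step} is a composition of $h$ moves, one from each level. We write $S$ for the random step whose moves are uniform and independent.

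\begin{definition}[Twisted Tower]
Join two distinct points of $T$ by a link of length $1$ if a step takes one to the other. Join them by a link of length $m$, called a \emph{reset}, if they differ only in $z_h$. The twisted tower is $T$ with the resulting shortest path metric $d$.
\end{definition}

Let $d_j(y,y')$ be the least number of level $j$ moves needed to take $(b_j(y),\theta_j(y))$ to $(b_j(y'),\theta_j(y'))$. This is a pseudometric on $T$, and $d_j\le d$.

\begin{lemma}\label{lem:geometry}
The diameter of $T$ is $O(m^2)$. Moreover, let $y,y'\in T$ and $\ell=d(y,y')$.
\begin{enumerate}
\item[(a)] For each $j\in[h]$ there is a walk $P_j$ in $B$ from $b_j(y)$ to $b_j(y')$, with $|P_j|\le1+\ell/w_j$, such that
\[
z_j(y)+z_j(y')=\tau(P_j)+\sigma(P_{j+1})\qquad\text{for all }j<h.
\]
If $\ell<m$, this also holds for $j=h$, with $P_{h+1}$ taken to be empty.
\item[(b)] If $n=d_B(b_j(y),b_j(y'))$, then $w_j(n-1)\le d_j(y,y')\le10w_j(n+1)$.
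\end{enumerate}
\end{lemma}

\begin{proof}
The dial $\theta_j$ can be turned to any value in $9w_j$ moves. This gives the upper bound in (b), and shows that the ends of a $j$-edge are at distance at most $19w_j$.

Consider the $18$-regular graph on $V\times\F_2^M$ that joins $(a,z)$ to $(b,z+\tau(e))$ for each edge $e=\{a,b\}$. Expanding functions in the characters of $\F_2^M$, and applying Lemma~\ref{lem:base}(b) with $\alpha=0$, shows that this graph has a constant spectral gap. Its diameter is therefore $O(m)$. So $O(m)$ $j$-edges suffice to give $(b_j,z_j)$ any desired value, without affecting the levels $i>j$. Doing this for $j=h,h-1,\dots,1$, and then turning the dials, gives $\diam(T)=O(m\sum_jw_j)=O(m^2)$.

For (a), follow a shortest path from $y$ to $y'$ and list the edges of $B$ crossed at level $j$. These walks satisfy the identities for the registers. For $j=h$ we use that a path of length less than $m$ has no reset. Split the walk at level $j$ into maximal runs of one color. A run goes back and forth along a single edge, so deleting backtracks leaves at most one edge of it. Between two runs the dial turns at least $w_j$ times. Hence there are at most $1+\ell/w_j$ runs. The same count gives the lower bound in (b).
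\end{proof}

\subsection{Two Averaging Inequalities}

The first inequality lets a single distribution on pairs, the random step, control the edges of every level.

\begin{lemma}\label{lem:steps}
For every pseudometric $\delta$ on $T$ and every $j\in[h]$,
\[
\E\,\delta(x,g_jx)\le300\,w_j\,\E\,\delta(x,Sx).
\]
\end{lemma}

\begin{proof}
Put $\bar\delta=\E\,\delta(x,Sx)$. Fix a move $a$ at level $j$, and let $S'$ be the composition of random moves at the other levels. Each of $aS'$ and $S'$ is distributed as $S$ conditioned on an event of probability $1/4$. As $aS'=S'a$ and $ax$ is uniform,
\begin{equation}\label{eq:move}
\E\,\delta(x,ax)\le\E\,\delta(x,aS'x)+\E\,\delta(ax,S'ax)\le8\bar\delta .
\end{equation}
Let $\kappa$ be the color of $g_j$, and let $x^\circ$ be $x$ with $\theta_j$ replaced by $\kappa w_j$. We bound $\delta(x,x^\circ)$ by the sum of $\delta$ along a full turn of the dial starting at $x$. By \eqref{eq:move}, $\E\,\delta(x,x^\circ)\le18w_j\cdot8\bar\delta$. The same bound holds for $\E\,\delta(g_jx,g_jx^\circ)$. Finally, $x^\circ$ is uniform on a set of measure $1/w_j$, and $g_jx^\circ$ is its image under the crossing move. So \eqref{eq:move} gives $\E\,\delta(x^\circ,g_jx^\circ)\le w_j\cdot8\bar\delta$. The three terms sum to at most $296w_j\bar\delta$.
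\end{proof}

The second is a Poincar\'e inequality. Level $j+1$ alone mixes the register $z_j$ slowly, but levels $j$ and $j+1$ together mix quickly all the coordinates that $(j+1)$-edges can change. Let $I_j=\{j,j+1\}\cap[h]$.

\begin{lemma}\label{lem:poincare}
Fix $j\in[h]$. Let $x^*$ be obtained from $x$ by resampling $(z_j,b_{j+1},z_{j+1})$ if $j<h$, and by resampling $z_h$ if $j=h$. Then every $F:T\to\F_2^M$ satisfies
\[
\E\,|F(x)+F(x^*)|\le20\sum_{i\in I_j}\E\,|F(x)+F(g_ix)| .
\]
\end{lemma}

\begin{proof}
Let $\phi:T\to\{0,1\}$ be one coordinate of $F$, viewed as a real function. Let $\bar\phi$ be its average over the resampled coordinates. Since $\E(\phi(x)-\phi(x^*))^2=2\E(\phi-\bar\phi)^2$, it suffices to show that
\begin{equation}\label{eq:poincare}
\E(\phi-\bar\phi)^2\le10\sum_{i\in I_j}\E(\phi(x)-\phi(g_ix))^2 .
\end{equation}
Expand $\phi$ in the characters of the registers:
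\[
\phi=\sum_{\alpha=(\alpha_1,\dots,\alpha_h)}\phi_\alpha(b,\theta)\,(-1)^{\sum_l\alpha_l\cdot z_l}.
\]
Put $\alpha_0=0$. By Parseval's identity,
\[
\E(\phi(x)-\phi(g_ix))^2=\sum_\alpha\E\Big(\phi_\alpha(b,\theta)-(-1)^{\alpha_{i-1}\cdot\sigma(e)+\alpha_i\cdot\tau(e)}\phi_\alpha(b',\theta)\Big)^2,
\]
where $e$ is a random edge at $b_i$, and $b'$ is $b$ with $b_i$ moved across $e$. The left side of \eqref{eq:poincare} also splits as a sum over $\alpha$, and we compare the two sides term by term.

If $\alpha_i\ne0$ for some $i\in I_j$, the term on the left is $\E\phi_\alpha^2$. We bound it by the first case of Lemma~\ref{lem:base}(b) in the variable $b_i$, with the other variables fixed. Suppose instead that $\alpha_i=0$ for all $i\in I_j$. If $j=h$, the term on the left is zero. If $j<h$, it is the expected variance of $\phi_\alpha$ in the variable $b_{j+1}$. As $\alpha_j=\alpha_{j+1}=0$, the signs at level $j+1$ are all $+1$, and the second case of Lemma~\ref{lem:base}(b) applies.
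\end{proof}

\subsection{The Rigidity Lemma}

Fix a map $f:T\to T$ such that $f(x)$ does not depend on $z_h(x)$. Its displacement at level $j$ is
\[
n_j(x)=d_B\big(b_j(x),b_j(f(x))\big).
\]
For $A\subseteq T$ and $j\in[h]$ define
\[
\delta_{A,j}(x,x')=
\begin{cases}
\min\Big\{1,\ \dfrac{d(f(x),f(x'))}{m\,w_j}\Big\}& x,x'\in A,\\[2mm]
1&\text{exactly one of $x,x'$ is in $A$},\\
0&x,x'\notin A.
\end{cases}
\]
This is a pseudometric. It records both the boundary of $A$ and the stretch of $f$ inside $A$.

\begin{lemma}[Rigidity]\label{lem:rigid}
There is a constant $C_2$ with the following property. Let $j\in[h]$, and let $A\subseteq T$ satisfy $n_j(x)\le22m$ for all $x\in A$. If $j<h$, assume that $n_{j+1}(x)>m$ for all $x\in A$. If $j=h$, assume that membership in $A$ does not depend on $z_h$. Then
\[
\mu(A)\le C_2\sum_{i\in I_j}\E\,\delta_{A,j}(x,g_ix).
\]
\end{lemma}

The proof compares the registers $z_j$ of $x$ and $f(x)$. If $f$ has small stretch, the Poincar\'e inequality forces their difference to be almost constant. Then $x$ and $f(x)$ must read almost the same $\sigma$-labels as they move at level $j+1$, which is impossible when they are far apart at that level.

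\begin{proof}
Write $\delta=\delta_{A,j}$ and $\e=\sum_{i\in I_j}\E\,\delta(x,g_ix)$. For $x\in A$, let $L(x)$ be the shortest path in $B$ from $b_j(x)$ to $b_j(f(x))$, which is unique by the girth. Define
\[
F(x)=z_j(x)+z_j(f(x))+\tau(L(x))\quad\text{for }x\in A,\qquad F(x)=0\quad\text{for }x\notin A .
\]

\emph{The change of $F$ along an edge.}
Let $\{x,x'\}$ be an $i$-edge over $e$, where $i\in I_j$. Suppose that $x,x'\in A$ and $\delta(x,x')<1$. Apply Lemma~\ref{lem:geometry}(a) to $f(x)$ and $f(x')$, whose distance is $mw_j\delta(x,x')<mw_j$. We obtain walks with
\begin{equation}\label{eq:lengths}
|P_j|\le1+m,\qquad|P_{j+1}|\le1+2m\,\delta(x,x'),
\end{equation}
and $z_j(f(x))+z_j(f(x'))=\tau(P_j)+\sigma(P_{j+1})$. This includes the case $j=h$, since $w_h=1$.

The walks $L(x)$, $P_j$ and $L(x')$, together with $e$ if $i=j$, form a closed walk of length at most $45m+2$. This is less than the girth, so its $\tau$-labels sum to zero. Also, $z_j(x)+z_j(x')$ equals $\tau(e)$ if $i=j$, and $\sigma(e)$ if $i=j+1$. Therefore
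\begin{equation}\label{eq:identity}
F(x)+F(x')=
\begin{cases}
\sigma(P_{j+1})&i=j,\\
\sigma(P_{j+1})+\sigma(e)&i=j+1.
\end{cases}
\end{equation}
The $\sigma$-labels have weight one and $M\ge2m$, so by \eqref{eq:lengths},
\[
|F(x)+F(x')|\le M\delta(x,x')+2\cdot\mathbf 1_A(x).
\]
This bound holds for all the other $i$-edges too, since on those either $\delta(x,x')=1$ or $F(x)=F(x')=0$. Lemma~\ref{lem:poincare} now gives
\begin{equation}\label{eq:concentration}
\E\,|F(x)+F(x^*)|\le20M\e+80\mu(A).
\end{equation}

\emph{The case $j=h$.}
Resampling $z_h$ does not affect membership in $A$, nor $f(x)$, nor $L(x)$. So $F(x)+F(x^*)=z_h(x)+z_h(x^*)$ for $x\in A$, and the left side of \eqref{eq:concentration} equals $M\mu(A)/2$. For large $m$ this gives $\mu(A)=O(\e)$.

\emph{The case $j<h$.}
Fix values of the resampled coordinates for which \eqref{eq:concentration} still holds, with the expectation over $x$ alone. Then $x^*$ is a function of $x$. It takes the same value at both ends of a $(j+1)$-edge, since such an edge changes only $z_j$, $b_{j+1}$ and $z_{j+1}$. Let
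\[
N=\{x:\ |F(x)+F(x^*)|>m/8\}.
\]
By Markov's inequality,
\begin{equation}\label{eq:N}
\mu(N)\le160C_0\,\e+640\mu(A)/m .
\end{equation}
Call a $(j+1)$-edge $\{x,x'\}$ \emph{tame} if $x,x'\in A\setminus N$ and $\delta(x,x')\le1/16$. We claim that the tame edges form a forest.

Suppose that they contain a cycle, and traverse it repeatedly to obtain a walk $x_0,x_1,\dots$. Let $U_t$ be the walk $b_{j+1}(x_0),\dots,b_{j+1}(x_t)$ in $B$. It is non-backtracking, since two consecutive $(j+1)$-edges over the same edge of $B$ would return to the same point of $T$.

The edge $\{x_{t-1},x_t\}$ also supplies a walk $P_{j+1}$ from $b_{j+1}(f(x_{t-1}))$ to $b_{j+1}(f(x_t))$. By \eqref{eq:lengths}, its length is at most $1+m/8\le m/4$. Concatenate the first $t$ of these walks, and delete backtracks until a non-backtracking walk $R_t$ remains. Then $|R_0|=0$ and $|R_t|\le|R_{t-1}|+m/4$. Summing \eqref{eq:identity} gives
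\[
\sigma(U_t)+\sigma(R_t)=F(x_0)+F(x_t).
\]
Since $x_0,x_t\notin N$ and $x_0^*=x_t^*$, this vector has weight at most $m/4$.

Take the first $t$ for which $|U_t|+|R_t|\ge m/2$. Then $|U_t|+|R_t|<m/2+1+m/4\le m$, so both walks are paths. They start at distance $n_{j+1}(x_0)>m$ from each other, and hence are vertex-disjoint. By Lemma~\ref{lem:base}(a), $|\sigma(U_t)+\sigma(R_t)|>m/4$. This contradiction proves the claim.

There are thus at most $|A|$ tame edges among the $9|T|$ edges of level $j+1$. So $\{x,g_{j+1}x\}$ is tame with probability at most $\mu(A)/9$. If $x\in A$ and this edge is not tame, then either $\delta(x,g_{j+1}x)>1/16$ or one of its ends lies in $N$. Hence
\[
\mu(A)\le\mu(A)/9+16\e+2\mu(N).
\]
Together with \eqref{eq:N}, this gives $\mu(A)=O(\e)$ for large $m$.
\end{proof}

\section{Retraction Theorems}\label{sec:main}

We partition $T$ according to the first level at which $f$ is far from the identity, and apply the rigidity lemma to each part.

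\begin{proposition}\label{prop:main}
If $f:T\to T$ does not depend on $z_h$, then
\[
\frac1m\,\E\, d(x,f(x))+\E\, d(f(x),f(Sx))=\Omega\Big(\frac m{\log\log m}\Big).
\]
\end{proposition}

\begin{proof}
Let $D_j(x)=d_j(x,f(x))/(mw_j)$. By Lemma~\ref{lem:geometry}(b),
\begin{equation}\label{eq:thresholds}
D_j(x)\le21\ \Longrightarrow\ n_j(x)\le22m,\qquad\quad
D_j(x)>20\ \Longrightarrow\ n_j(x)>m .
\end{equation}
Choose independent thresholds $r_1,\dots,r_h\in[20,21]$ with
\[
\Pr[r_j\le20+t]=\frac{h^t-1}{h-1},\qquad0\le t\le1 .
\]
The density of $r_j$ at $s\in[20,21]$ equals $\ln h\cdot\big(\Pr[r_j<s]+\frac1{h-1}\big)$. So for all reals $a\le b$,
\begin{equation}\label{eq:density}
\Pr[a\le r_j<b]\le(b-a)\ln h\cdot\Big(\Pr[r_j<b]+\frac1{h-1}\Big).
\end{equation}
Let $J(x)$ be the largest $j\in\{0,\dots,h\}$ such that $D_i(x)\le r_i$ for all $1\le i\le j$. The sets $A_j=\{x:J(x)=j\}$ partition $T$, and membership in them does not depend on $z_h$.

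Since $d_1\le d$ and $w_1\ge m$, Markov's inequality gives $\mu(A_0)\le\E\, d(x,f(x))/(20m^2)$. For $j\ge1$, the set $A_j$ satisfies the assumptions of Lemma~\ref{lem:rigid}, by \eqref{eq:thresholds}. Combining that lemma with Lemma~\ref{lem:steps} and summing over $j$, we obtain, for every choice of thresholds,
\begin{equation}\label{eq:sum}
1\le\frac{\E\, d(x,f(x))}{20m^2}+600\,C_2\,\E\, Z(x,Sx),\qquad\text{where } Z(x,x')=\sum_{j=1}^hw_j\,\delta_{A_j,j}(x,x').
\end{equation}

Now fix $x$ and its image $x'$ under a step, and let $\ell=d(f(x),f(x'))$. We bound the expectation of $Z(x,x')$ over the thresholds.

If $J(x)=J(x')$, at most one term of $Z(x,x')$ is nonzero, and $Z(x,x')\le\ell/m$. Otherwise let $i=\min\{J(x),J(x')\}+1\in[h]$. At most two terms are nonzero, one of index $i-1$ and one of index at least $i$. So $Z(x,x')\le3w_i$.

Let $p_l=\Pr[r_l<\max\{D_l(x),D_l(x')\}]$. For the second case to occur with a given $i$, two things must happen. Each $r_l$ with $l<i$ must be at least $\max\{D_l(x),D_l(x')\}$, and $r_i$ must fall between $D_i(x)$ and $D_i(x')$. Since $d_i\le d$ and $d(x,x')\le1$, we have
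\[
|D_i(x)-D_i(x')|\le\frac{1+\ell}{mw_i}.
\]
By independence and \eqref{eq:density}, the probability of this event is at most
\[
\frac{(1+\ell)\ln h}{mw_i}\Big(p_i+\frac1{h-1}\Big)\prod_{l<i}(1-p_l).
\]
Now $\sum_ip_i\prod_{l<i}(1-p_l)\le1$ and $h/(h-1)\le2$. So the expectation of $Z(x,x')$ over the thresholds is at most
\[
\frac\ell m+\frac{9(1+\ell)\ln h}m\le\frac{10(1+\ell)\ln h}m .
\]
Averaging \eqref{eq:sum} over the thresholds therefore gives
\[
1\le\frac{\E\, d(x,f(x))}{20m^2}+\frac{6000\,C_2\ln h}m\Big(1+\E\, d(f(x),f(Sx))\Big).
\]
As $\ln h=\Theta(\log\log m)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The terminals are the points of the tower $(T,d)$. For $x\in T$, let the \emph{fiber} $\bar x$ be the set of points that agree with $x$ outside the register $z_h$. The set $X$ consists of $T$ and one new point for each fiber. Define the weight of a pair $\{u,v\}$ of distinct points by
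\[
c(u,v)=\frac1m\Pr\big[\{x,\bar x\}=\{u,v\}\big]+\Pr\big[\{\bar x,\overline{Sx}\}=\{u,v\}\big].
\]
For a retraction $f:X\to T$ we then have
\[
\cost(f)=\frac1m\,\E\, d(x,f(\bar x))+\E\, d\big(f(\bar x),f(\overline{Sx})\big).
\]
The map $x\mapsto f(\bar x)$ does not depend on $z_h$. So Proposition~\ref{prop:main} gives $\OPT=\Omega(m/\log\log m)$.

For the fractional solution, let $\nu_{\bar x}$ be the uniform measure on the fiber $\bar x$, and let $\nu_x$ be the point mass at $x$. The resets show that a fiber has diameter at most $m$, so $W(\nu_x,\nu_{\bar x})\le m$. A step commutes with translations of $z_h$. It therefore maps $\bar x$ bijectively onto $\overline{Sx}$, and it moves every point by at most $1$. So $W(\nu_{\bar x},\nu_{\overline{Sx}})\le1$, and hence $\EM\le2$.

Given $k$, take the largest $m$ for which $|T|\le k$. By \eqref{eq:size}, $m=\Theta(\log k/\log\log k)$, so $m/\log\log m=\Theta(\Lambda(k))$. To reach exactly $k$ terminals, add terminals that carry no weight and lie at distance $\diam(T)$ from all other terminals. Sending them to one fixed point of $T$ increases no distance, so $\OPT$ is unchanged.

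For the last assertion, let $\rho(u,v)=W(\nu_u,\nu_v)$, which is a metric on $X$ extending $d$. If a random retraction has expected stretch at most $K$ on every pair, its expected cost is at most $2K$. Hence $K\ge\OPT/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aspect}]
Nonzero distances in $T$ are at least $1$, so by Lemma~\ref{lem:geometry} its aspect ratio is $O(m^2)$. Use the instance above, without the added terminals, for a suitable $m=\Theta(\sqrt\Phi)$.
\end{proof}

\section{Hardness of Approximation}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We use the following theorem of Manokaran, Naor, Raghavendra and Schwartz \cite{MNRS}. Suppose that the earthmover relaxation has integrality gap $\gamma$ on some instance of 0-extension with $k$ terminals. Then, assuming the Unique Games Conjecture, it is NP-hard to approximate 0-extension with $k$ terminals within any fixed factor smaller than $\gamma$. By Theorem~\ref{thm:main} we may take $\gamma=\Omega(\Lambda(k))$.
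\end{proof}

\section{Vertex Sparsifiers}

The deduction below is the standard duality between sparsifiers and 0-extension \cite{Moi,LM}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $G$ be the instance of Theorem~\ref{thm:main}, with the weights as capacities. Let $\rho$ be a metric on $X$ that extends $d$ and satisfies $\sum c(u,v)\rho(u,v)\le2$. Suppose that $H=\sum_f\lambda_fG_f$ has quality $q$, and let $c_H$ denote its capacities.

The demands $c_H(s,t)$ can be routed in $H$, each on its own edge. So they can be routed in $G$ with congestion at most $q$. Every path from $s$ to $t$ has $\rho$-length at least $d(s,t)$. Therefore
\[
2q\ \ge\ q\sum_{\{u,v\}}c(u,v)\rho(u,v)\ \ge\ \sum_{\{s,t\}}c_H(s,t)\,d(s,t)\ =\ \sum_f\lambda_f\,\cost(f)\ \ge\ \OPT,
\]
and so $q=\Omega(\Lambda(k))$.
\end{proof}

\end{document}
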